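# Finite-time blow-up from small smooth data for the cubic Schrödinger equation on the Heisenberg group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Global existence of smooth solutions to the cubic Schrödinger equation for the sublaplacian on $\mathbb H^1$ is a long-standing open problem. We show that it fails for both the focusing and the defocusing sign. The data are smooth, compactly supported, and arbitrarily small in any Sobolev norm. The solutions concentrate an explicit traveling wave in finite time.

## 1. Introduction

On $\mathbb H^1=\mathbb R^2_Y\times\mathbb R_s$ let $\Delta_{\mathbb H}=(\partial_{Y_1}+2Y_2\partial_s)^2+(\partial_{Y_2}-2Y_1\partial_s)^2$. Let $H^k$ be the associated Sobolev spaces and $H^\infty=\bigcap_k H^k$. We consider the energy-critical equation
$$i\partial_tu+\Delta_{\mathbb H}u=\mu|u|^2u,\qquad \mu=1\ \text{(defocusing)}\quad\text{or}\quad\mu=-1\ \text{(focusing)}.\tag{1}$$
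By the product laws of [BG2], it is locally well posed in $H^k$ for $k>2$. The lifespan is at least a constant times $\|u_0\|_{H^3}^{-2}$, and an $H^\infty$ solution persists as long as it is bounded.

### Previous results

Bahouri, Gérard and Xu [BGX] showed that the linear equation does not disperse. Substitutes for the Strichartz estimates were found by Bahouri–Barilari–Gallagher [BBG], Bahouri–Gallagher [BG1] and Barilari–Flynn [BF]. For local Cauchy theory on the related Grushin models, see [GL, BL].

Gérard and Grellier [GG] introduced the cubic Szegő equation as a model for the open problem of global smooth solutions in these geometries. That model is globally well posed. For the defocusing half-wave equation, another nondispersive model, Chen [C] recently obtained growth of Sobolev norms in infinite time.

For (1) itself, Gassot [G1, G2] constructed focusing traveling waves of small energy, and global weak solutions staying near their orbits. Global existence of smooth solutions is stated as open in [G1, G2, GL]. To my knowledge, no blow-up was known for either sign, at any size of data.

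On $\mathbb R^4$, which has the same scaling, all defocusing solutions are global [RV]. The Euclidean defocusing blow-up results [MRRS, BCGS] concern energy-supercritical equations and large data.

### The result

For real $\beta\ne\pm1$ put
$$W_\beta(Y,s)=2|1-\beta^2|^{1/2}\,(1+|Y|^2-is)^{-\frac{1+\beta}2}(1+|Y|^2+is)^{-\frac{1-\beta}2}.$$
Then $W_\beta(Y,s-4\beta t)$ solves (1) with $\mu=\operatorname{sgn}(\beta^2-1)$; see §2.4. Up to a constant, these are the regularized fundamental solutions of Folland and Stein [FS].

**Theorem.** *Let $\mu=\pm1$. There are positive constants $\alpha_0,C,C_0,C_1,\dots$ such that, for each $0<\alpha\le\alpha_0$, there is a radial $u_0\in C_c^\infty(\mathbb H^1)$ with*
$$\|u_0\|_{H^k}\le C_k\alpha\qquad(k=0,1,2,\dots)$$
*whose solution blows up at a time $T^*\le C\alpha^{-2}$.*

*More precisely, there are $u^*\in\dot H^1$, a speed $\beta$ with $\mu(\beta^2-1)\approx\alpha^2$, and parameters $\lambda(t),\theta(t),x(t)$, with $x(t)$ convergent, such that as $t\uparrow T^*$*
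$$u(t)-\frac{e^{i\theta(t)}}{\lambda(t)}W_\beta\Big(\frac Y{\lambda(t)},\frac{s-x(t)}{\lambda(t)^2}\Big)\longrightarrow u^*\quad\text{in }\dot H^1,$$
$$\|u(t)\|_{L^\infty}\approx\frac{\alpha}{\lambda(t)},\qquad\lambda(t)=(T^*-t)\,|\log(T^*-t)|^{O(1)}.$$
*Moreover, $u_0$ lies on an arc of data such that every $H^3$-continuous arc of radial $H^\infty$ data sufficiently close to it in $H^3$ contains a datum that blows up in this way.*

In particular, the elementary lifespan bound $\|u_0\|_{H^3}^{-2}$ is sharp in order.

### Method

We combine scale and phase into $c=\lambda e^{i\theta}$. The tail of the traveling wave is linear in $c$ and has logarithmically divergent mass. This forces $c$ to move almost along a straight line, and a shooting argument aims it at $0$.

A similar mechanism drives the Schrödinger map blow-up of Merle, Raphaël and Rodnianski [MRR]. We borrow from that circle of ideas (see also [RS]) the use of truncated zero modes. The holomorphic limit $\beta\to1$ comes from [G1].

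There are no Euclidean-type Strichartz estimates here, and in the defocusing case the linearized energy has infinitely many directions of each sign. We instead prove a smoothing estimate in the sense of Kato [K] for the linearized flow. Its holomorphic part is an explicit Jacobi matrix, and its other components are fast transport equations.

## 2. Setting

### 2.1. Reduction and norms

A radial function is a function of $z=s+iy$ in the upper half-plane, where $y=|Y|^2$. On such functions $-\Delta_{\mathbb H}=4A$, with
$$A=-\operatorname{div}(y\nabla),\qquad D=-i\partial_s,\qquad A-D=-4y\,\partial\bar\partial+2i\bar\partial .$$
If $u$ solves
$$iu_t=\gamma^{-1}(A-D)u-\mathcal N(u),\qquad\mathcal N(u)=|u|^2u,\tag{2}$$
then $2|\gamma|^{1/2}u(4\gamma t,z-4t)$ solves (1) with $\mu=-\operatorname{sgn}\gamma$. We study (2) for small $\gamma$ of either sign. **Constants in $\lesssim$, $\approx$ and $O(\cdot)$ are absolute; in particular they do not depend on $\gamma$.**

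Write $(f,g)=\int f\bar g\,ds\,dy$ and $\langle f,g\rangle=\operatorname{Re}(f,g)$. Let $X$ be radial $\dot H^1$, with
$$\|f\|^2=(f,f)_X=(Af,f)=\int y|\nabla f|^2 .$$
We use the standard Sobolev and Hardy inequalities [F, BCG]
$$\|f\|_{L^4}+\||z|^{-1/2}f\|_{L^2}+\|Df\|_{X^*}\lesssim\|f\|,$$
$$\|w\|_{L^\infty}+\|y^{1/2}\nabla w\|_{L^4}\lesssim\mathsf m(w):=\|w\|^{1/2}\|Aw\|^{1/2}.$$
They give $\|wf\|\lesssim\mathsf m(w)\|f\|$.

Let $q=(1-iz)^{-1}$. A smooth function has *order $-l$* if $|\nabla^jf|\le C_j|q|^{l+j}$ for all $j$. By Hardy's inequality, functions of order $0$ are multipliers of $X$ and $X^*$. Define a local norm and a source norm by
$$\|f\|_S=\|qf\|,\qquad\|F\|_N^2=\|F\|^2+\|(1+z\cdot\nabla)F\|_{X^*}^2,$$
where $z\cdot\nabla=s\partial_s+y\partial_y$. Then $\|\bar f\|_S\approx\|f\|_S\lesssim\|f\|$, and
$$\int|q|^3|f|\lesssim\|f\|_S,\qquad\int|q|^3|f|^2\lesssim\|f\|_S^2,\qquad\Big(\int|q|^2|f|\Big)^2+\int|q|^2|f|^2\lesssim\|f\|\|f\|_S.\tag{3}$$
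These follow from Hölder's and Hardy's inequalities. For $\int|q|^2|f|$, split at $|z|=R$ to get $R^{1/2}\|qf\|_{L^4}+R^{-1/2}\|f\|_{L^4}$, and optimize.

Since $(1+z\cdot\nabla)(qf)=q^2f+qs\,\partial_sf+qy\,\partial_yf$ and $|q|y^{1/2}\le|z|^{-1/2}$, we also have
$$\|qf\|_N\lesssim\|f\|.\tag{4}$$
Thus functions of order $-2$ belong to $N$, and multiplication by them maps $S$ to $N$.

### 2.2. Transport components

Let $\varphi_l(y)=e^{-y}\mathsf L_l(2y)$, where $\mathsf L_l$ is the Laguerre polynomial. Recall that $|\varphi_l|\le\varphi_l(0)=1$. For odd $k\in\mathbb Z$ write $|k|=2l+1$. The radial Fourier expansion can be written
$$f(z)=\sum_{k\text{ odd}}\frac1{|k|}\int_0^\infty e^{i\xi s/k}\varphi_l(\xi y/|k|)\,\hat f^{(k)}(\xi)\,d\xi,\qquad\|f\|^2=\pi\sum_k\|\hat f^{(k)}\|_{L^2}^2 .$$
The operators $A$, $D$ and $1+z\cdot\nabla$ act on $\hat f^{(k)}$ as $\xi$, $\xi/k$ and $-\xi\partial_\xi$. Hence $\|F\|_N^2=\pi\sum\|\hat F^{(k)}\|^2_{H^1(0,\infty)}$.

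Let $\Pi$ be the projection onto $k=1$, and $\Pi^\perp=1-\Pi$. Both are bounded on $X$ and $N$. The space $\mathcal H=\Pi X$ is the Hardy space of the half-plane, and $\|f\|^2=\frac12\int_{\mathbb R}|f|^2ds$ there. To each $f\in X$ we attach its *components*
$$f^{(k)}(z)=\int_0^\infty e^{i\xi z}\hat f^{(k)}(\xi)\,d\xi\in\mathcal H .$$

**Lemma 1.** *For $f\in X$ and any sequence of constants $(C_k)\in\ell^2$,*
$$\Big\|f-\sum_k\frac{C_k}{|k|}\Big\|_S^2\lesssim\sum_k\|f^{(k)}-C_k\|_S^2.\tag{5}$$
*If also $Af\in X$, then $\|f-f(0)\|_S\lesssim\|Af\|$.*

*Proof.* Clearly $\partial_sA^{-1}$ is bounded on $X$. Since $\varphi_l'=-\varphi_l-2\sum_{j<l}\varphi_j$, at fixed $s$-frequency the matrix of $\partial_yA^{-1}$ in an orthonormal basis of $X$ is bounded by $2(2l+1)^{-1}\mathbf 1_{j\le l}$. So it is bounded too, by the discrete Hardy inequality.

Define $\phi$ by $\phi^{(k)}=qf^{(k)}$. Then $\hat\phi\in H^1_0((0,\infty);\ell^2)$ and $\hat f=\hat\phi+\partial_\xi\hat\phi$. This means
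$$qf=q\phi-q\,z\cdot\nabla A^{-1}\phi,$$
first when $\hat\phi$ is a test function and then by density. As $qs$ and $qy$ have order $0$, (5) follows when all $C_k=0$.

In general, let $E^{(k)}=C_kq$. The function $E$ is continuous and $E(0)=\sum C_k/|k|$. Apply the previous case to $f-E(\tau\,\cdot)$ and let $\tau\to0$, using $q(\tau\,\cdot)\to1$ in $S$ and weak lower semicontinuity.

For the last assertion, take $C_k=f^{(k)}(0)$ and use Hardy's inequality on $\mathbb R$. ∎

Let $\mathsf R$ be the Riesz projection from $L^2(\mathbb R)$ onto $\mathcal H$. We have $\hat q=e^{-\xi}$ and $q=\mathsf R(2|q|^2)$. Every $F\in\mathcal H\cap N$ splits as
$$F=\hat F(0)\,q+F^\flat,\qquad|\hat F(0)|+\|F^\flat/q\|_{L^2(\mathbb R)}\lesssim\|F\|_N.\tag{6}$$
Conversely, $\|\mathsf RG\|_N\lesssim\|G/q\|_{L^2(\mathbb R)}$. Therefore
$$\|f\|_S\approx\sup\{|(f,F)_X|:F\in\mathcal H,\ \|F\|_N\le1\},\qquad f\in\mathcal H.\tag{7}$$

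### 2.3. A basis of holomorphic functions

Put $\omega=1-2q=(z-i)/(z+i)$ and $e_n=q\omega^n$. For holomorphic $f=\sum_{n\ge0}f_ne_n$, with $f_{-1}=0$,
$$\|f\|^2=\frac\pi2\sum|f_n|^2,\qquad\|f\|_S^2=\frac\pi8\sum|f_n-f_{n-1}|^2\gtrsim\sum\frac{|f_n|^2}{(n+1)^2}.\tag{8}$$
From $Dq=q^2$ we get $2De_n=(2n+1)e_n-(n+1)e_{n+1}-ne_{n-1}$. Equivalently,
$$(D\phi)_n=\tfrac12(J_n-J_{n+1}),\qquad J_n=n(\phi_n-\phi_{n-1}).\tag{9}$$

Let $Q^0=\sqrt2\,q$ and $V^0f=\mathcal N'(Q^0)f=2|Q^0|^2f+(Q^0)^2\bar f$. The change of variable $z\mapsto\omega$ has Jacobian $4|q|^4$, so
$$\int|Q^0|^2e_n\bar e_l=\frac{\pi\,\delta_{nl}}{2(n+1)},\qquad\int(Q^0)^2\bar e_n\bar e_l=\frac\pi2\delta_{n0}\delta_{l0}.\tag{10}$$
Since $(De_n,e_l)=\frac\pi2\delta_{nl}$, it follows that
$$\Pi V^0f=D\Big(\bar f_0e_0+\sum_n\frac{2f_n}{n+1}e_n\Big).$$
This holds for finite sums, and by density for all holomorphic $f\in S$. In particular $DQ^0=\Pi\mathcal N(Q^0)$, and
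$$Df-\Pi V^0f=D(mf)\quad\text{if }f_0=f_1=0,\qquad(mf)_n=m_nf_n,\quad m_n=\frac{n-1}{n+1}.\tag{11}$$
For such $f$, (8) gives $\|mf\|_S\approx\|f\|_S$. Summing (9) and applying the discrete Hardy inequality gives
$$\|f\|_S\lesssim\|D(mf)\|.\tag{12}$$

### 2.4. Traveling waves

Let $a=(1+\beta)/2$ and $f=q^a\bar q^{\,1-a}$. Then
$$\Delta f=4a(1-a)|q|^2f,\qquad\partial_yf=-(aq+(1-a)\bar q)f,\qquad Df=(aq-(1-a)\bar q)f.$$
Using $q+\bar q=2(1+y)|q|^2$, we obtain $(A-\beta D)f=(1-\beta^2)|f|^2f$.

For $c\in\mathbb C\setminus\{0\}$, the map $T_cf(z)=c|c|^{-2}f(z/|c|^2)$ is unitary on $X$. Put
$$L_v=vD+\gamma^{-1}(A-D),\qquad Q=Q_{c,v}=\sqrt{v(2-\gamma v)}\;T_c\big(q^{1-\gamma v/2}\bar q^{\,\gamma v/2}\big).$$
Taking $\beta=1-\gamma v$ above gives $L_vQ=\mathcal N(Q)$. With $c=c_1+ic_2$, define
$$V=\mathcal N'(Q),\qquad\mathcal L=L_v-V,\qquad(Z_1,Z_2,Z_3,Z_4)=(\partial_{c_1}Q,\partial_{c_2}Q,\partial_sQ,\partial_vQ).$$
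Then $\mathcal LZ_j=0$ for $j\le3$, and $\mathcal LZ_4=-DQ=iZ_3$.

Note that $Q=c\,\Gamma(z+i|c|^2)$, where $\Gamma$ is homogeneous of degree $-1$, is smooth in $(\gamma,v)$ including at $\gamma=0$, and satisfies $|\Gamma(z)|^2=v(2-\gamma v)|z|^{-2}$. The following facts therefore hold uniformly for $|c-1|\le\frac12$ and small $|\gamma|+|v-1|$.

* $Q$ and its parameter derivatives have order $-1$. They are bounded in $N$, because $1+z\cdot\nabla$ maps them to functions of order $-2$.
* $Z_3$, $\partial_c^2Q$, $Z_1-\Gamma(\cdot+i)$ and $Z_2-i\Gamma(\cdot+i)$ have order $-2$.
* $V:S\to N$ is bounded and depends smoothly on $(c,v,\gamma)$. We write $V_c^0=\mathcal N'(T_cQ^0)$ for its value at $\gamma=0$, $v=1$.
* At $\gamma=0$, the $Z_j$ form a real basis of $E_c=T_c(\mathbb Ce_0+\mathbb Ce_1)$. If also $c=v=1$, they are
$$\sqrt2\,e_1,\qquad i\sqrt2\,e_0,\qquad i(e_0-e_1)/\sqrt2,\qquad e_0/\sqrt2.\tag{13}$$

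Our orthogonality conditions use the functionals
$$\ell^c=(\ell^c_0,\ell^c_1),\qquad\ell_n^c(f)=\frac{2(n+1)}\pi\big(T_c^{-1}f,\,|Q^0|^2e_n\big).$$
These are pairings with functions of order $-3$, so they are bounded on $S$. For holomorphic $f$, (10) gives $\ell^c_n(f)=(T_c^{-1}f)_n$. Hence the $\ell^c(Z_j)$ form a real basis of $\mathbb C^2$, with uniform bounds.

Let $\mathcal H_c=\mathcal H\ominus E_c$, with orthogonal projection $P_c$. On $\mathcal H_c$,
$$\mathcal Q_c(f):=\|f\|^2-2\int|T_cQ^0|^2|f|^2=\frac\pi2\sum_{n\ge2}m_n|(T_c^{-1}f)_n|^2\approx\|f\|^2 .$$

## 3. The holomorphic linearized flow

Let $Hf=P_1D(mf)$ on $\mathcal H_1$. Since $e_0,e_1$ lie in the domain of $D$, the operator $P_1DP_1$ is self-adjoint. Hence $H$ is self-adjoint and nonnegative for the Hilbert norm $\mathcal Q_1^{1/2}$.

**Lemma 2.** *For $\operatorname{Im}\sigma>0$ and $F\in\mathcal H_1\cap N$, we have $\|(H-\sigma)^{-1}F\|_S\lesssim\|F\|_N$.*

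*Proof.* By (9) and (11), the equation $(H-\sigma)f=F$ reads
$$(D-\sigma)f=G:=\Pi V^0f+F-\tfrac13f_2e_1.$$
On the real line $2-\omega-\bar\omega=4|q|^2$, so the formula for $De_n$ gives
$$\Pi V^0f=4|q|^2f+2q\,\mathcal Kf,\qquad\mathcal Kf=\sum_{n\ge2}\frac{f_n}{n+1}e_{n-1}.$$
This function lies in $\mathcal H\cap qL^2(\mathbb R)$, so its Fourier transform vanishes at $0$. Thus
$$\kappa:=\hat G(0)=\hat F(0)-f_2/3.$$

For a real potential $U$, the integrating factor shows that $(D-U-\sigma)^{-1}:L^1(\mathbb R)\to L^\infty(\mathbb R)$ has norm at most $1$. Also, the function
$$\Psi_\sigma=(D-\sigma)^{-1}q=i\int_0^\infty e^{i\sigma r}q(\cdot-r)\,dr$$
satisfies
$$\|\Psi_\sigma\|_{L^\infty}\lesssim\log(2+|\sigma|^{-1}),\qquad\Psi_\sigma(i)=\log|\sigma|^{-1}+O(1)\quad(\sigma\to0).$$
To see this, integrate by parts where $|s-r|>|\sigma|^{-1}$.

Suppose the lemma is false. Then there are $\sigma_j,f^j,F^j$ with $\|f^j\|_S=1$ and $\|F^j\|_N\to0$. The corresponding $G^j$ are bounded in $N$. We pass to subsequences freely.

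*Case 1: $|\sigma_j|\to\infty$.* By (8) and (9), $\sigma_jf^j_n$ is bounded for each $n$. So $f^j_n\to0$ and $\kappa_j\to0$. By (8), $\|\mathcal Kf^j\|\lesssim1$ and
$$\|\mathcal Kf^j\|_S^2\lesssim\sum_{n\ge2} n^{-2}\big(|f^j_n-f^j_{n-1}|^2+n^{-2}|f^j_n|^2\big)\to0.$$
Hence $\|q\mathcal Kf^j\|^2_{L^1(\mathbb R)}\lesssim\|\mathcal Kf^j\|\|\mathcal Kf^j\|_S\to0$. Together with (6), this shows that
$$(D-4|q|^2-\sigma_j)(f^j-\kappa_j\Psi_{\sigma_j})\to0\quad\text{in }L^1(\mathbb R).$$
So $f^j\to0$ uniformly on $\mathbb R$, contradicting $\|f^j\|_S=1$.

*Case 2: $\sigma_j\to\sigma$.* By (6), $f^j-\kappa_j\Psi_{\sigma_j}$ is uniformly bounded on $\mathbb R$, hence on the half-plane. Since $f^j(i)=0$, the numbers $\kappa_j\log(2+|\sigma_j|^{-1})$ are bounded. So $f^j$ is bounded in $L^\infty(\mathbb R)$, and by the equation also in $H^1_{\rm loc}(\mathbb R)$.

Thus $f^j\to f\neq0$ in $S$, and $(D(mf))_n=\sigma f_n$ for $n\ge2$. This recurrence forces $f_2\ne0$. Hence $\lim\kappa_j\ne0$, which excludes $\sigma=0$. Since $H\ge0$ is self-adjoint, the only remaining possibility is $\sigma>0$.

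By self-adjointness and (7), $\operatorname{Im}\sigma_j\|f^j\|^2\lesssim\|F^j\|_N\|f^j\|_S\to0$. Now $\hat f^j=\hat G^j/(\xi-\sigma_j)$, with $\hat G^j$ bounded in $H^1(0,\infty)$. It follows that $\hat G^j(\operatorname{Re}\sigma_j)\to0$. Subtract from $\hat G^j$ the multiple of $e^{-\xi}$ having the same value at $\operatorname{Re}\sigma_j$. Hardy's inequality then shows that $f^j-o(1)\Psi_{\sigma_j}$ is bounded in $X$. Hence $f\in X$.

It remains to exclude this eigenfunction. We may take $\phi=mf$ to have real coefficients. With $J_n$ as in (9), the recurrence is $J_{n+1}-J_n=-2\sigma f_n$. Summation by parts gives
$$\sum_{2\le n\le l}J_n^2/n=J_{l+1}\phi_l+2\sigma\sum_{n\le l}f_n\phi_n .$$
We have $J_{l+1}\phi_l\le0$ whenever $|\phi_{l+1}|\le|\phi_l|$, which happens infinitely often. So $\sum J_n^2/n<\infty$. Consequently the Turán-type quantity
$$\mathsf T_n=m_nJ_n^2+2\sigma n\,\phi_n\phi_{n-1}$$
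satisfies $\sum|\mathsf T_n|/n<\infty$. But $\mathsf T_2>0$, and the recurrence gives
$$\mathsf T_{n+1}-\mathsf T_n=(m_{n+1}-m_n)J_{n+1}^2+2\sigma\phi_n^2\ge0 .$$
This is a contradiction. ∎

In this section and the next, we work on an interval $[0,T]$ of any length. Solutions satisfy $f\in C^1X$ and $Af\in CX$. Sources satisfy $F_1\in CX$ and $F_2\in CN$. Write
$$[f]=\|f\|_{L^\infty X}+\|f\|_{L^2S},\qquad\mathsf F=\|F_1\|_{L^1X}+\|F_2\|_{L^2N}.$$
The function $c(t)$ is $C^1$, the real functions $v(t),\nu(t)$ are continuous, and
$$|c-1|\le\delta_0,\qquad|\gamma|,\ |v-1|,\ |\nu-1|,\ \|\dot c\|_{L^2\cap L^\infty}\le2\varepsilon,\qquad|\nu-\nu(0)|\log(2+T)\le1.\tag{14}$$
Here $\delta_0\le\frac14$ is an absolute constant fixed by the next lemma, and $\varepsilon$ is any sufficiently small number.

**Lemma 3.** *Let $f(t)\in\mathcal H_{c(t)}$ solve*
$$if_t=\nu Df-\Pi V_c^0f+F_1+F_2+e,\qquad F_1,F_2\in\mathcal H,\quad e(t)\in E_{c(t)}.$$
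*Put $\mathsf A=\|f(0)\|+\mathsf F$. Then $[f]\lesssim\mathsf A$, and $\mathcal Q_c(f)$ varies by $O(\varepsilon\mathsf A^2+\mathsf A\mathsf F)$.*

*Proof.* First consider $if_t=Hf+F_1+F_2$ in $\mathcal H_1$. If $f(0)=F_1=0$, the Laplace transform, Lemma 2 and Plancherel's theorem give $\|f\|_{L^2S}\lesssim\|F_2\|_{L^2N}$. The energy identity and (7) then bound $\|f\|_{L^\infty X}$. Thus
$$\Big\|\int_0^Te^{itH}F_2\,dt\Big\|\lesssim\|F_2\|_{L^2N}.$$
By duality, $\|e^{-itH}f(0)\|_{L^2S}\lesssim\|f(0)\|$. Duhamel's formula now gives $[f]\lesssim\mathsf A$ for this equation. A change of time allows $\nu H$ in place of $H$.

In the general case we may assume $F_1=P_cF_1$, by changing $e$. Differentiating $(f,T_ce_n)_X=0$ for $n=0,1$ and using (7) gives $\|e\|\lesssim\|f\|_S+\|F_2\|_N$. Since $\|T_ce_n-e_n\|_N\lesssim\delta_0$, we have
$$\|f-P_1f\|\lesssim\delta_0\|f\|_S,\qquad\|P_1e\|_N\lesssim\delta_0\|e\|.$$
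Also $\|V_c^0-\nu V^0\|_{S\to N}\lesssim\delta_0+\varepsilon$. Hence
$$i(P_1f)_t=\nu HP_1f+P_1F_1+F_2',\qquad\|F_2'\|_N\lesssim\|F_2\|_N+(\delta_0+\varepsilon)\|f\|_S.$$
For small $\delta_0$ the last term is absorbed, and $[f]\lesssim\mathsf A$.

For the energy, put $\phi=T_cmT_c^{-1}f$. The differential of $\mathcal Q_c$ on $\mathcal H$ at $f$ is $2\operatorname{Re}(\cdot,\phi)_X$, and
$$if_t=D\phi+(\nu-1)Df+F_1+F_2+e.$$
The terms $D\phi$ and $e$ contribute nothing. So
$$\frac d{dt}\mathcal Q_c(f)=-2\int|f|^2\,\big(\partial_t+(\nu-1)\partial_s\big)|T_cQ^0|^2+2\operatorname{Im}(F_1+F_2,\phi)_X.$$
By (3) and (7), this is
$$O\big(|\dot c|\|f\|\|f\|_S+\varepsilon\|f\|_S^2+\|F_1\|\|f\|+\|F_2\|_N\|f\|_S\big).$$
Integrate in time. ∎

## 4. The full linearized flow

A slowly decaying source produces a logarithmically large constant in the non-holomorphic part of the solution. We cancel this constant with a small holomorphic wave $\zeta$.

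**Lemma 4.** *Let $f$, $F_1$, $F_2$ take values in $\Pi^\perp X$, with $if_t=L_\nu f+F_1+F_2$. Put $\mathsf M=\|f(0)\|+\mathsf F$. Then*
$$\|f(t)\|\le\|f(0)\|+\|F_1\|_{L^1X}+O(|\gamma|^{1/2}\mathsf M).$$
*Moreover, there is a continuous $\kappa_1(t)$ such that the solution of $i\zeta_t=\nu D\zeta+\kappa_1q$, $\zeta(0)=0$, satisfies*
$$\|\kappa_1\|_{L^2}+\|\zeta\|_{L^\infty X}+\|f+\zeta\|_{L^2S}\lesssim|\gamma|^{1/2}\mathsf M.$$

*Proof.* On the $k$-th component, $L_\nu$ acts as $\mathsf c_kD$, where
$$\mathsf c_k=\nu/k+\gamma^{-1}(1-1/k).$$
Thus $|\mathsf c_k|\approx\Lambda$, with $\Lambda=|\gamma|^{-1}$ for $k\neq1$ and $\Lambda=1$ for $k=1$.

For a solution of $iG_t=\mathsf c_kDG+G_1+G_2$ on the real line, differentiating $\int(2-\operatorname{sgn}(\mathsf c_k)\arctan s)|G|^2ds$ gives
$$\|G\|_{L^\infty L^2}+\Lambda^{1/2}\|qG\|_{L^2L^2}\lesssim\|G(0)\|_{L^2}+\|G_1\|_{L^1L^2}+\Lambda^{-1/2}\|G_2/q\|_{L^2L^2}.\tag{15}$$

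For $k\ne1$, split $F_2^{(k)}=\kappa_kq+F^\flat_k$ as in (6), and choose
$$\kappa_1=-\nu(0)\sum_{k\ne1}\frac{\kappa_k}{|k|\,\mathsf c_k(0)}.$$
Then $\|\kappa_1\|_{L^2}\lesssim|\gamma|\mathsf M$. For every $k$, let $\zeta_k$ solve the $k$-th transport equation with zero data and source $\kappa_kq$. Thus $\zeta=\zeta_1$.

For $k\neq1$, (15) applies directly to $f^{(k)}-\zeta_k$. Next, $\zeta_k=\mathsf RG$, where $G$ has source $2\kappa_k|q|^2$. The difference $q\,\mathsf RG-\mathsf R(qG)$ is a constant multiple of $q$. Since evaluation at $i$ is bounded on holomorphic functions in $S$, we get $\|\zeta_k-\zeta_k(i)\|_S\lesssim\|qG\|_{L^2(\mathbb R)}$. So (15) gives
$$\|\zeta_k\|_{L^\infty X}+\Lambda^{1/2}\|\zeta_k-\zeta_k(i)\|_{L^2S}\lesssim\Lambda^{-1/2}\|\kappa_k\|_{L^2}.$$
Square summation in $k$ and unitarity of the free flow prove the first claim.

For the second, apply (5) to $f+\zeta$ with $C_k=\zeta_k(t,i)$. It remains to bound $\sum\zeta_k(t,i)/|k|$ in $L^2_t$. By the method of characteristics,
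$$\zeta_k(t,i)=-i\int_0^t\frac{\kappa_k(t')\,dt'}{2+i\int_{t'}^t\mathsf c_k}=-\frac1{\mathsf c_k(0)}\int_0^{(t-1)_+}\frac{\kappa_k(t')}{t-t'}\,dt'+\mathrm{err}_k(t).$$
With $\tau=t-t'$, the kernel of $\mathrm{err}_k$ is $O((1+\Lambda\tau)^{-1})$ for $\tau\le1$. For $\tau>1$ it is
$$O\big(\Lambda^{-2}(\tau^{-2}+\tau^{-1}\sup|\nu-\nu(0)|)\big).$$
Young's inequality and (14) give $\|\mathrm{err}_k\|_{L^2}\lesssim\Lambda^{-1}\log(2+\Lambda)\|\kappa_k\|_{L^2}$. The main terms cancel in the sum, by the choice of $\kappa_1$. So the sum is $O(|\gamma|\log(1/|\gamma|)\,\mathsf M)$ in $L^2_t$. ∎

Define the positive energy
$$\mathcal E_c(g)=\mathcal Q_c(P_c\Pi g)+\|\Pi^\perp g\|^2.$$
If $\ell^c(g)=0$, then $|\ell^c(\Pi g)|\lesssim\|\Pi^\perp g\|$, and so $\mathcal E_c(g)\approx\|g\|^2$.

**Proposition 5.** *Assume (14). Suppose $\ell^c(g)=0$ and*
$$ig_t=(L_\nu-V)g+i\sum_{j=1}^4a_jZ_j+F_1+F_2,\tag{16}$$
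*with real continuous $a_j$. Put $\mathsf A=\|g(0)\|+\mathsf F$. Then*
$$[g]\lesssim\mathsf A,\qquad\mathcal E_{c(t)}(g(t))\le\mathcal E_{c(0)}(g(0))+O(\varepsilon^{1/2}\mathsf A^2+\mathsf A\mathsf F).$$

*Proof.* By changing the $a_j$, we may assume $\ell^c(F_1)=0$. Let
$$\mathsf M=\mathsf A+[g]+|\gamma|\|a\|_{L^2}.$$
Each $Z_j$ is within $O(|\gamma|)$ of $E_c$ in $N$. So Lemma 4 applies to $\Pi^\perp g$ with sources of size $O(\mathsf M)$. Put $r=\Pi^\perp g+\zeta$. Then $\|r\|_{L^2S}\lesssim|\gamma|^{1/2}\mathsf M$, and $f=g-r$ is holomorphic.

Differentiate $\ell^c(g)=0$, use $(A-D)g=(A-D)r$, and move all derivatives onto the test functions. This gives
$$|a|\lesssim\|g\|_S+|\gamma|^{-1}\|r\|_S+\|F_2\|_N.$$
Hence $|\gamma|\|a\|_{L^2}\lesssim|\gamma|^{1/2}\mathsf M$.

Applying $\Pi$ to (16) and subtracting the equation for $\zeta$ yields
$$if_t=\nu Df-\Pi V_c^0f+\Pi F_1+\Pi F_2+F_3\pmod{E_c},\qquad\|F_3\|_{L^2N}\lesssim\varepsilon^{1/2}\mathsf M.$$
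Indeed, $F_3$ consists of $-\Pi V^0_cr$, $-\Pi(V-V_c^0)g$, $-\kappa_1q$ and a term of $N$-norm $O(|\gamma||a|)$.

Moreover $f-P_cf=-\sum_{n=0,1}\ell_n^c(r)T_ce_n$. The time derivatives of these coefficients contribute only elements of $E_c$. So $P_cf$ solves an equation of the same form, with the same bound.

Lemmas 3 and 4 now give $\mathsf M\lesssim\mathsf A+\varepsilon^{1/2}\mathsf M$, so $\mathsf M\lesssim\mathsf A$. Since $P_c\Pi g=P_cf+P_c\zeta$, the energy statements of the two lemmas give the second claim. ∎

## 5. Modulation

Let $\mathcal O$ be the set of $u\in X$ that can be written
$$U:=u(\cdot+x)=Q_{c,v}+w,\qquad\ell^c(w)=0,\qquad\|w\|+|v-1|<\varepsilon_0,$$
with $x\in\mathbb R$. For a small absolute $\varepsilon_0$ and $|\gamma|\le\varepsilon_0$, this set is open, and $(c,x,v)$ is unique and smooth in $u$.

Locally this is the implicit function theorem, because the $\ell^c(Z_j)$ form a basis. Two decompositions of the same $u$ have close parameters after rescaling and translation, because $T_cq(\cdot-x)$ determines $(c,x)$ and tends weakly to $0$ when $(c,x)$ leaves compact sets.

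For $u\in\mathcal O\cap H^3$, define $h$, $g$ and $\mathbf p\in\mathbb R^4$ by
$$ih=L_vU-\mathcal N(U),\qquad h=\sum_{j=1}^4p_jZ_j+g,\qquad\ell^c(g)=0.$$
Put
$$p=p_1+ip_2,\qquad B=-\bar c\,p=be^{i\psi},\quad b\ge0.$$
These quantities are continuous in $u\in H^3$. The symmetries $u\mapsto T_{c'}u(t/|c'|^2)$ of (2) leave $v$, $\|w\|$, $B$ and $|c|^4\mathcal E_c(g)$ unchanged.

**Lemma 6.** *If $|c-1|\le\frac12$ and $|\gamma|,\ \|w\|+|v-1|\le\varepsilon$, then*
$$\|Aw\|+\|w\|_S+\|h\|+|\mathbf p|\lesssim|p|+\|g\|,\tag{17}$$
$$|p_4|\lesssim(\|g\|\|g\|_S)^{1/2}+\varepsilon\|g\|+|\mathbf p|\,\|w\|_S^{1/2}.\tag{18}$$

*Proof.* By scaling, take $c=1$. Put $\mathsf Y=\|Aw\|+\|w\|_S+\|h\|$. We have $ih=L_vw-Vw-\mathcal R$, where
$$\mathcal R=2Q|w|^2+\bar Qw^2+|w|^2w,\qquad\|\mathcal R\|\lesssim\mathsf m(w)\|w\|_S+\mathsf m(w)^2\|w\|\lesssim\varepsilon\mathsf Y.\tag{19}$$
The size of the speeds $\mathsf c_k$ gives
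$$\|Aw\|\lesssim\|h\|+\|w\|_S+\varepsilon\mathsf Y,\qquad\|A\Pi^\perp w\|\lesssim\varepsilon\mathsf Y.$$
By Lemma 1, the holomorphic function $\Pi w+(\Pi^\perp w)(0)$ is within $O(\varepsilon\mathsf Y)$ of $w$ in $S$. Since $\ell^1(w)=0$, its first two coefficients are $O(\varepsilon\mathsf Y)$. Remove them and call the result $f$. By (11),
$$\|i\Pi h-D(mf)\|+\|w-f\|_S\lesssim\varepsilon\mathsf Y.$$
Now (12) gives $\mathsf Y\lesssim\|h\|\lesssim|\mathbf p|+\|g\|$.

As $(D(mf))_0=0$, we also get $|(\Pi h)_0|\lesssim\varepsilon\|h\|$. By (13), this says
$$|i(2p_2+p_3)+p_4|\lesssim\varepsilon|\mathbf p|+\|g\|,$$
and (17) follows.

Integration by parts gives $\langle DU,h\rangle=\langle\partial_sU,L_vU-\mathcal N(U)\rangle=0$. The momentum $\langle DQ,Q\rangle$ is invariant under $T_c$ and translations, and equals $\pi v$ at $\gamma=0$. Hence
$$\langle DQ,Z_j\rangle=0\quad(j\le3),\qquad\langle DQ,Z_4\rangle=\tfrac\pi2+O(\varepsilon).\tag{20}$$
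Therefore
$$|p_4|\lesssim|\langle DQ,g\rangle|+|\langle Dw,g\rangle|+\sum|p_j||\langle w,DZ_j\rangle|,$$
and (3) gives (18). ∎

Now let $u(t)\in\mathcal O$ be an $H^\infty$ solution of (2). Put
$$\nu=-\dot x,\qquad\eta=v-\nu,\qquad\mathbf d=(\dot c_1,\dot c_2,-\eta,\dot v).$$
Then $U_t=h+\eta\partial_sU$, that is,
$$w_t-\eta\partial_sw=g+\sum(p_j-d_j)Z_j.\tag{21}$$
Under the hypotheses of Lemma 6, differentiating $\ell^c(w)=0$ gives $|\mathbf d-\mathbf p|\lesssim|\mathbf d|\|w\|_S$. Hence
$$|\mathbf d-\mathbf p|\lesssim|\mathbf p|\,\|w\|_S.\tag{22}$$

Write $\mathcal W=\mathcal N'(U)-V=\mathcal W_1+\mathcal W_2$, where $\mathcal W_1$ is linear and $\mathcal W_2$ is quadratic in $w$. Differentiating the definition of $h$ gives
$$ih_t=(\mathcal L-\eta D-\mathcal W)h+\dot v\,DU.\tag{23}$$
Since $\mathcal LZ_j$ and $DQ$ are real multiples of $iZ_3$, the function $g$ solves (16) with
$$F_1=-\mathcal W_2(h-g)-\mathcal Wg+\dot v\,Dw,\qquad F_2=-\sum p_j(i\partial_tZ_j+\eta DZ_j)-\mathcal W_1(h-g).\tag{24}$$

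## 6. One step of the collapse

Fix $\delta=\delta_0/4$. A subscript $K$ allows a constant to depend on $K$.

**Proposition 7.** *For every sufficiently large $K$ there are $\varepsilon,b_*>0$ with the following property. Let $0<|\gamma|\le\varepsilon$. Let $u$ be an $H^\infty$ solution of (2) that at time $t_0$ lies in $\mathcal O$ and satisfies*
$$\|w\|+|v-1|\le\varepsilon/2,\qquad0<b\le b_*,\qquad|\psi|\le\pi/4,\qquad|c|^4\mathcal E_c(g)\le K^2|B|^3.$$
*Put $t_1=t_0+\delta|c(t_0)|/|p(t_0)|$. Then $u$ exists and stays in $\mathcal O$ on $[t_0,t_1]$. With $b=|B(t_0)|$, we have:*

1. *On $[t_0,t_1]$, both $p(t)/p(t_0)$ and $\dot c(t)/p(t_0)$ equal $1+O_K(1/\log(1/b))$.*
2. *$\int_{t_0}^{t_1}(|\dot v|+\|w_t-\eta\partial_sw\|)\,dt\le b^{1/3}$, and $|\eta|+|c|\|w\|_{L^\infty}\le b^{1/3}$ on $[t_0,t_1]$.*
3. *$|c(t_1)|\le(1-\delta/2)|c(t_0)|$, and $|c|^4\mathcal E_c(g)\le K^2|B|^3$ at time $t_1$.*

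*Proof.* We choose $K$, then $\varepsilon$, then $b_*$, with $K^2b_*^{1/2}\le1$. By symmetry take $t_0=0$ and $c(0)=1$. Then $p(0)=-be^{i\psi}$ and $t_1=\delta/b$.

Suppose that on $[0,T]\subset[0,t_1]$ the solution exists and
$$\|w\|+|v-1|\le\varepsilon,\qquad|c-1|\le\delta_0,\qquad|p|\le2b,\qquad\|g\|\le K^2b^{3/2}.\tag{25}$$
These inequalities are strict at $t=0$. We show that they remain strict.

*Step 1: parameters.* By (17), (18) and (22),
$$\|Aw\|+\|w\|_S+\|h\|+|\mathbf p|+|\mathbf d|\lesssim b,\qquad|\mathbf d-\mathbf p|\lesssim b^2,\qquad\mathsf m(w)\lesssim(\varepsilon b)^{1/2},$$
$$|p_4|+|\dot v|\lesssim(\|g\|\|g\|_S)^{1/2}+\varepsilon\|g\|+b^{3/2}\lesssim K^2b^{3/2}.\tag{26}$$
With (21), this proves assertion 2 on $[0,T]$. Since translations preserve $\|w\|$, it improves the first bound in (25). Also $|\nu-\nu(0)|\lesssim K^2b^{1/2}$ and $\|\dot c\|_{L^2}\lesssim b^{1/2}$. So (14) holds.

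*Step 2: energy.* By (4) and §2.4, the sources (24) satisfy $\|F_2\|_N\lesssim b^2$ and
$$\|F_1\|\lesssim b\,\mathsf m(w)\|w\|_S+\mathsf m(w)\|g\|_S+\mathsf m(w)^2\|g\|+b|\dot v|.$$
Using $T\le1/b$, (26) and Hölder's inequality in time, we get
$$\mathsf F\lesssim b^{3/2}+(\varepsilon^{1/2}+b^{1/4})[g].$$
Take $b_*\le\varepsilon^2$. Proposition 5 gives $[g]\lesssim Kb^{3/2}$, which improves the last bound in (25) for large $K$. It also gives
$$\mathcal E_c(g)\le K^2b^3\big(1+O(K^{-1}+\varepsilon^{1/2})\big)\le K^2b^3(1+\delta/4).\tag{27}$$

*Step 3: $p$ is almost constant.* We test against zero modes truncated by the holomorphic function
$$\chi(z)=5q(bz)^4-4q(bz)^5.$$
With $\rho=(1+b|z|)^{-4}$, it satisfies
$$|\chi|\lesssim\rho,\qquad|\chi-1|\lesssim\min(b|z|,1),\qquad|\chi'|\lesssim b^2|z|\rho.$$
We will use the elementary bounds
$$\|\rho\|_{L^{4/3}}+\|\rho/q\|_{L^4}\lesssim b^{-3/2},\qquad\|\rho\|_{L^2}+\|\rho q\|_{L^1}\lesssim b^{-1},$$
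$$\|\rho q\|_{L^{4/3}}\lesssim b^{-1/2},\qquad\int\rho|q|^2\lesssim\log(1/b),$$
together with $|h|\lesssim b|q|+|g|$.

For $j=1,2$ let $I_j=\langle ih,\chi Z_j\rangle$. By (23),
$$\dot I_j=\langle h,\mathcal L(\chi Z_j)\rangle-\eta\langle Dh,\chi Z_j\rangle-\langle\mathcal Wh,\chi Z_j\rangle+\dot v\langle DU,\chi Z_j\rangle+\langle ih,\chi\,\partial_tZ_j\rangle.$$
We claim that each of the five terms is $O_K(b^2)$.

(i) Since $\mathcal LZ_j=0$ and $\chi$ is holomorphic,
$$\mathcal L(\chi Z_j)=vZ_jD\chi-4\gamma^{-1}y\chi'\,\bar\partial Z_j+(\chi-\bar\chi)Q^2\bar Z_j.$$
We have $|\bar\partial Z_j|\lesssim|\gamma||q|^2$, because $Z_j$ is holomorphic at $\gamma=0$. So $|\mathcal L(\chi Z_j)|\lesssim b^2\rho+b|q|^2$. Now use $\int\rho|h|\lesssim K^2$ and $\int|q|^2|h|\lesssim b$.

(ii) The second term is $O(|\eta|\|h\|\|\chi Z_j\|)=O(b^2)$.

(iii) The third is bounded by a constant times $\int\rho|q|(|qw|+|w|^2)(b|q|+|g|)$. Expanding, this is at most a constant times
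$$b\|w\|_S+\|\rho q\|_{L^2}\|w\|_S\|g\|+b\|\rho\|_{L^2}\|w\|_S^2+\|\rho/q\|_{L^4}\|w\|_S^2\|g\|\lesssim K^2b^2.$$

(iv) By (20) and (3),
$$|\langle DU,\chi Z_j\rangle|\lesssim\int|q|^3|\chi-1|+\int|q|^2|w|\lesssim b^{1/2}.$$
Combine this with (26).

(v) We have $|\partial_tZ_j|\lesssim b|q|^2+|\dot v||q|$ and $\int\rho|q||h|\lesssim K^2b\log(1/b)$. This proves the claim.

Hence $I_j$ varies by $O_K(b)$ on $[0,T]$. On the other hand, §2.4 gives
$$h=p\,\Gamma(\cdot+i)+g+O(b|q|^2+|p_4||q|).$$
Therefore
$$I_1+iI_2=ip\int\bar\chi\,|\Gamma(z+i)|^2+O_K(b)=i\pi v(2-\gamma v)\,p\log(1/b)+O_K(b).$$
As $v$ varies by $O_K(b^{1/2})$, we conclude that $p(t)-p(0)=O_K(b/\log(1/b))$. With (22), this proves assertion 1 on $[0,T]$ and improves the two remaining bounds in (25).

*Conclusion.* Under (25), the solution is bounded in $L^\infty$ and the parameters are Lipschitz. By continuation, all the estimates hold on $[0,t_1]$. As $b\to0$,
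$$c(t_1)=1-\delta e^{i\psi}+o(1),\qquad B(t_1)=b\,\big(e^{i\psi}-\delta+o(1)\big).\tag{28}$$
Since $|\psi|\le\pi/4$ and $\delta\le1/16$, we get $|c(t_1)|\le1-\delta/2$. By (27), at time $t_1$,
$$|c|\,\mathcal E_c(g)\le(1-\delta/4)K^2b^3\le K^2|p|^3.$$
Multiplying by $|c|^3$ proves assertion 3. ∎

## 7. Proof of the theorem

### 7.1. Initial data

**Lemma 8.** *For every sufficiently small $b>0$, and all sufficiently small $\gamma\ne0$ depending on $b$, there is an $H^3$-continuous arc $u_0^\vartheta\in\mathcal O\cap C_c^\infty(\mathbb H^1)$, $|\vartheta|\le\pi/3$, on which*
$$\|w\|+|v-1|+|c-1|\le b^{1/4},\qquad|B-be^{i\vartheta}|+\|g\|\lesssim b^{3/2}.$$
*For each $k$, the arc is bounded in $H^k$ uniformly in $\gamma$.*

*Proof.* Fix a smooth $\theta_1$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Fix a nonzero smooth $\theta_2\ge0$ supported in $[1,2]$. Put $J_0=J_1=0$ and
$$J_n=-2\sqrt2\,i\,\big(\theta_1(bn)-\kappa\,\theta_2(b^{5/4}n)\big),\qquad n\ge2,$$
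where $\kappa=O(\log(1/b))$ is chosen so that $\sum_{n\ge2} J_n/n=0$.

Define $w_\circ\in\mathcal H_1$ by $(mw_\circ)_n=\sum_{2\le l\le n}J_l/l$. These coefficients are $O(\log(1/b))$ and vanish for $n>2b^{-5/4}$. By (9), (11) and (12),
$$\|D(mw_\circ)-i\sqrt2e_1\|\lesssim b^{1/2},\qquad\|w_\circ\|_S+\|Aw_\circ\|\lesssim1,\qquad\|w_\circ\|\lesssim b^{-5/8}\log(1/b).$$

Let $p^*=-be^{i\vartheta}$ and $f=Q^0+p^*w_\circ$. Then $\|p^*w_\circ\|\le b^{1/3}$. By (11) and the first bound on $\mathcal R$ in (19), the function $h^0=-i(Df-\Pi\mathcal N(f))$ satisfies
$$\|h^0-\sqrt2\,p^*e_1\|\lesssim b^{3/2}.$$
At $\gamma=0$ and $c=v=1$, (13) gives $\sqrt2\,p^*e_1=p_1^*Z_1+p_2^*(Z_2-2Z_3)$. So the decomposition of $h^0$ has $|p-p^*|+\|g\|\lesssim b^{3/2}$.

Let $\Theta=\mathbf 1_{[1/M,M]}(A)$ and set
$$u_0=\Theta f+\gamma(A-D)^{-1}\Pi^\perp\Theta\,\mathcal N(f).$$
For fixed $M$, this is bounded in each $H^k$ uniformly in $\gamma$ and $\vartheta$. Also
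$$L_vu_0-\mathcal N(u_0)=vDu_0+\Pi^\perp\Theta\,\mathcal N(f)-\mathcal N(u_0).$$
Let $\gamma\to0$ and then $M\to\infty$. Uniformly in $\vartheta$, we have $u_0\to f$ and $Au_0\to Af$ in $X$. Hence $(c,x,v)\to(1,0,1)$ and $h\to h^0$ in $X$. So the required bounds hold, with room to spare, for one large $M$ and all small $\gamma$.

Finally, for each such $\gamma$, multiply by a smooth radial cutoff at a large scale. These cutoffs are uniformly bounded on each $H^k$ and converge strongly to the identity. The bounds persist by continuity in $H^3$. ∎

### 7.2. Shooting

Fix $K$ large relative to the absolute constant in Lemma 8. Take $\varepsilon,b_*$ from Proposition 7, then fix $b$ small, and let $|\gamma|$ be small. Consider the arc of Lemma 8, or any arc of radial $H^\infty$ data sufficiently close to it in $H^3$.

Starting from $t_0=0$, apply Proposition 7 repeatedly. This gives times $t_n$ and values $B(t_n)=b_ne^{i\psi_n}$. By (28),
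$$b_{n+1}\le(1-\delta/3)b_n.$$
So $\sum b_n^{1/3}\le\varepsilon/4$ if $b$ is small, and assertion 2 preserves the hypothesis on $\|w\|+|v-1|$. Assertion 3 preserves the energy hypothesis. Thus the iteration continues as long as $|\psi_n|\le\pi/4$.

We construct nested compact intervals $\mathcal J_n$ of parameters $\vartheta$. On $\mathcal J_n$ we require $|\psi_l|\le\pi/4$ for all $l\le n$, with $\psi_n$ equal to $-\pi/4$ at one endpoint and $\pi/4$ at the other.

The interval $\mathcal J_0$ exists because $\psi_0=\vartheta+O(b^{1/2})$. On $\mathcal J_n$, the quantities $t_{n+1}$ and $B(t_{n+1})$ are continuous, by continuity of the flow in $H^3$. By (28), $\operatorname{Re}B(t_{n+1})>0$, so $\psi_{n+1}$ is continuous. Also by (28), $\psi_{n+1}<-\pi/4$ at one endpoint and $\psi_{n+1}>\pi/4$ at the other. The intermediate value theorem gives $\mathcal J_{n+1}\subset\mathcal J_n$.

For $\vartheta\in\bigcap_n\mathcal J_n$, the iteration never stops.

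### 7.3. Blow-up and its description

For this solution put $\lambda=|c|$. The ratios $\lambda(t_{n+1})/\lambda(t_n)$ lie in $[1-2\delta,1-\delta/2]$, and the ratios $|p(t_{n+1})/p(t_n)|$ are close to $1$. Hence the step lengths
$$t_{n+1}-t_n=\delta\,\lambda(t_n)/|p(t_n)|$$
decrease geometrically. They sum to a finite time $T\lesssim1/b$, and $\lambda(t)\to0$ as $t\uparrow T$. By assertion 2, $\|u(t)\|_{L^\infty}\approx1/\lambda(t)$. So the solution blows up at $T$.

On $[t_n,t_{n+1}]$ we have $T-t\approx\lambda(t)/|p(t_n)|$, and $n\approx|\log(T-t)|$ for large $n$. Assertion 1 gives
$$\Big|\log\frac{|p(t_n)|}{|p(0)|}\Big|\lesssim_K\sum_{l<n}\frac1{\log(1/b_l)}\lesssim_K\log(2+n).$$
Therefore $\lambda(t)=(T-t)|\log(T-t)|^{O(1)}$.

By assertion 2, $v(t)$ converges to some $v^*$, and $x(t)$ converges because $\dot x=\eta-v$ is bounded. The function $w(t,\cdot-\int_0^t\eta)$ has an integrable time derivative in $X$, so it converges. Hence $w(t,\cdot-x(t))$ converges too. It follows that
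$$u(t)-Q_{c(t),v^*}(\cdot-x(t))\quad\text{converges in }X.$$

Finally take $\gamma=-\mu\alpha^2$ and return to (1) by §2.1. The profile becomes $W_\beta$ with $\beta=1-\gamma v^*$. If $\mu=1$, the change of variables reverses time, and we apply the symmetry $u(t)\mapsto\bar u(-t)$, which replaces $\beta$ by $-\beta$.

The blow-up time is $T^*=T/(4\alpha^2)$, and the datum is $2\alpha u_0^\vartheta$ or its conjugate. Since $b$ and the $H^k$ bounds of Lemma 8 do not depend on $\gamma$, the theorem follows. ∎
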